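\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\st}{\mathsf t}
\newcommand{\sj}{\mathsf j}
\newcommand{\sS}{\mathsf S}
\newcommand{\sB}{\mathsf B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

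\title[Stable shell crossing without symmetry]{The Stable Formation of Shell-Crossing Singularities for the Dust-Einstein System without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions to the dust-Einstein system form shell-crossing singularities from open sets of smooth initial data, with no assumption of symmetry or of vanishing vorticity. Along some flow line, the density and the scalar curvature blow up like the reciprocal of the remaining proper time, while the metric stays nondegenerate and H\"older continuous. The result covers all small perturbations of a Lema\^{\i}tre-Tolman-Bondi solution near a nondegenerate first shell crossing, for any mass and any cosmological constant. It also covers dilute clouds with a generic velocity profile, and hence open sets of asymptotically flat data arbitrarily close to those of Minkowski spacetime. The main difficulty is that the unbounded density drives a quasilinear wave equation whose solution acts back on the flow lines. To control this feedback, we adapt the commutation and elliptic estimates that Had\v zi\'c and Speck introduced to prove global existence for expanding dust. We combine them with a family of quantities that are nearly conserved up to the singularity.
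\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Dust, or pressureless fluid, is the standard model of cold matter in general relativity, and it is the model in which gravitational collapse was first computed \cite{OS}. The unknowns are a Lorentzian $4$-manifold $(\mathcal M,g)$, a density $\rho\ge0$ and a future-directed four-velocity $u$. They obey the \emph{dust-Einstein system}
\begin{equation}\label{E:DE}
\mathrm{Ric}-\tfrac12Rg+\Lambda g=\rho\,u\otimes u,\qquad
\dv_g(\rho u)=0,\qquad \nabla^g_uu=0,\qquad g(u,u)=-1,
\end{equation}
where $\Lambda\in\R$ is the cosmological constant. Taking the trace gives $R=4\Lambda+\rho$.

In spherical symmetry, \eqref{E:DE} is solved by the Lema\^{\i}tre-Tolman-Bondi (LTB) family
\begin{equation}\label{E:LTB}
g=-d\st^2+\sj^2d\chi^2+r^2g_{\mathbb S^2},\qquad u=\p_\st,\qquad
\rho=\frac{q(\chi)}{r^2\sj},\qquad \sj=\frac{\p_\chi r}{w(\chi)}.
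\end{equation}
Here $r(\st,\chi)$ solves an ordinary differential equation in $\st$ for each $\chi$. Yodzis, Seifert and M\"uller zum Hagen \cite{YSM} showed that $\sj$ can reach zero in finite time at positive $r$, outside of any black hole. The density then blows up. Such a singularity is called a \emph{shell crossing}.

This explicit analysis is possible because spherical symmetry excludes gravitational waves. Without symmetry, the unbounded density is the source in a wave equation for the metric, and the resulting tidal field bends the flow lines. To our knowledge, it has remained open whether shell crossing survives this interaction. \textbf{We prove that it does, for open sets of initial data.} The precise statements are Theorems \ref{T:weak} and \ref{T:LTB} and Corollary \ref{C:AF}.

\begin{theorem}[\textbf{Informal version of the main results}]
The following smooth initial data for \eqref{E:DE} form a shell crossing.
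\begin{enumerate}
\item All data sufficiently close to those induced by an LTB solution on a suitable slice before a nondegenerate first shell crossing.
\item All data that contain a large enough ball on which the geometry is nearly flat, the density is small and positive, and the velocity is near a given generic compactly supported profile.
\end{enumerate}
Along some flow line, $\rho$ is comparable to the reciprocal of the remaining proper time. Exactly one direction of the dust collapses, and the metric extends continuously to the singular point. The second class contains open sets of asymptotically flat data on $\R^3$ arbitrarily close to the Minkowski data.
\end{theorem}

\begin{remark}[\textbf{Comparison with focusing arguments}]
For irrotational dust, the Raychaudhuri equation shows that rapidly converging flow lines are incomplete. It does not show that the density blows up, because the solution could end earlier for another reason. Vanishing vorticity is also not an open condition. We instead control the whole solution up to the singular time.
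\end{remark}

\begin{remark}[\textbf{What is not proved}]
We follow the solution up to the first singular value of a local time function. We do not construct a Cauchy horizon, and we do not claim that the singularity is visible from null infinity. Our rate for the density is sharp, but we do not expect our upper bound for the full curvature tensor to be sharp.
\end{remark}

\subsection{Previous results and related work}
Local existence for \eqref{E:DE} is due to Four\`es-Bruhat \cite{FB}; see Choquet-Bruhat and Friedrich \cite{CBF} for isolated bodies. The system appears to lose a derivative, since the density is one derivative less regular than the velocity. Had\v zi\'c and Speck \cite{HS} recovered this derivative by commuting the wave equations with $u^\alpha\p_\alpha$ and then using an elliptic estimate. In this way they proved the future stability of the expanding homogeneous solutions with $\Lambda>0$. Fajman, Ofner and Wyatt \cite{FOW} used the same idea near the Milne spacetime. In these two works, expansion prevents singularities.

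The known singular dust solutions are symmetric or explicit. Besides \cite{YSM}, they include Christodoulou's central naked singularities \cite{Ch84} and the exact quasi-spherical solutions of Szekeres \cite{Sz}. Nolan \cite{No} constructed weak extensions beyond spherical shell crossings. Smith \cite{Sm} has recently analyzed the first shell crossings of generic spherical clouds and continued the solutions by thin shells. Nonspherical perturbations of the central singularity have been studied at the linear level; see, for example, \cite{DN}.

For dust without gravity, the flow lines are straight, and the first caustic is the pancake of Zel'dovich \cite{Ze}. Its generic structure is studied in \cite{ASZ,CEH}. With Newtonian gravity, Rampf and Frisch \cite{RF} treated nearly one-dimensional flows by perturbation theory. For fluids with pressure and without gravity, stable shock formation is known \cite{Ch07,LS,BSV}. With Einstein gravity, breakdown is known in plane symmetry \cite{RSt}, and the big bang of a stiff fluid is stable without symmetry \cite{RS}. At a big bang the spatial metric itself collapses, so that mechanism is different from the one studied here.

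\subsection{Methodology and a model problem}
Let $D=\p_t+v\cdot\nabla$, and consider on Minkowski spacetime the model
\[
\Box\phi=n,\qquad Dv=-\nabla\phi,\qquad Dn+n\dv v=0 .
\]
Let $\tau$ be the time left until the caustic. For free dust, the density has height $\tau^{-1}$ and varies on the length scale $\tau^{3/2}$. Neighboring flow lines obey $\ddot Y=-(\nabla^2\phi)Y$. Gravity is therefore a perturbation if $\int\tau\|\nabla^2\phi\|_{L^\infty}\,dt$ is small, and we need a bound for $\nabla^2\phi$ that is better than $\tau^{-2}$.

\subsubsection{Trading a spatial derivative for a material one}
The usual energy estimate in backward light cones, followed by Sobolev embedding, gives only $|\nabla^2\phi|\les\tau^{-9/4}$. The idea of \cite{HS} is that $\Box$ is elliptic modulo terms containing $D$, because $D$ is timelike. One can thus estimate $\nabla^2\phi$ in terms of $Dn$ in place of $\nabla n$. In \cite{HS} this saves a derivative. Near a caustic it also saves a power of $\tau$, since $\nabla$ costs $\tau^{-3/2}$ while $D$ costs $\tau^{-1}$. The bound improves to
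\[
|\nabla^2\phi|\les\tau^{-7/4},
\]
which suffices. Two changes to the argument of \cite{HS} are needed. We commute $D$ with the first-order system for $\p\phi$, so that second derivatives of $v$ do not appear. We also cut the source into dyadic pieces in $\tau$, and commute only while a given piece is active. This prevents the nonintegrable coefficient $|\nabla v|\sim\tau^{-1}$ from producing a Gronwall loss. See Proposition \ref{P:wave}.

\subsubsection{Recovering the length scale}
We must also prove that the true solution varies on the scale $\tau^{3/2}$. For free dust, this follows from the smoothness of the flow map in the particle labels. Our bounds on the metric are too weak to give such smoothness. We use instead some combinations of derivatives of $v$ and of the Jacobian $J$ of the flow that are exactly conserved for free dust. Every term in their time derivatives contains the gravitational force, and can be estimated by counting derivatives. One of them bounds
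\[
\nabla^2\log J+2\,\nabla\log J\otimes\nabla\log J
\]
by $\tau^{-3}$. The maximum principle then yields $|\nabla\log J|\les\tau^{-3/2}$.

We borrow two devices from the theory of shocks. As in Christodoulou \cite{Ch07}, the minimum of a Jacobian measures the time to blowup. As in Buckmaster, Shkoller and Vicol \cite{BSV}, we combine pointwise bounds for a few derivatives with an $L^2$ bound at high order, and interpolate.

\subsection{Plan of the paper}
Sect.~\ref{S:notation} fixes notation. Sect.~\ref{S:system} contains the equations in wave coordinates and the local theory. Sect.~\ref{S:boot} introduces the class of data and the bootstrap assumptions. Sect.~\ref{S:linear} proves the linear estimates, which we apply to the dust in Sect.~\ref{S:dust} and to the metric in Sect.~\ref{S:metric}. The main theorems are in Sect.~\ref{S:main}. Appendix \ref{A:data} constructs initial data, and Appendix \ref{A:Sobolev} lists the calculus inequalities that we use.

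\section{Notation}\label{S:notation}

\subsection{Coordinates and derivatives}
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. Our results are local in space, and it is convenient to work on a torus $\T^3=\R^3/(\ell\mathbb Z)^3$ with coordinates $(t,x)$. We identify functions on $\T^3$ with periodic functions on $\R^3$. We write $\nabla$ for the spatial coordinate gradient, $\p$ for the spacetime coordinate gradient and $\p_y$ for the gradient in the particle label $y$. Tensors are treated as arrays of scalar components. The symbol $\sS(\cdot)$ stands for an array of smooth functions of its arguments, which may change from line to line.

\subsection{Norms and constants}
We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the norms of $L^2(\T^3)$ and $L^\infty(\T^3)$, and $B_d$ for the ball of radius $d$ about the origin. Sect.~\ref{S:boot} introduces a constant $L$ that bounds the data, and two bootstrap constants $K$ and $K'$. A constant written $C_L$ depends only on $L$ and $\ell$. In Sects.~\ref{S:boot}--\ref{S:metric}, a constant written $C$, or implied by $\les$ or $\approx$, depends only on $L$, $\ell$ and $K$. In particular, it does not depend on $K'$.

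\section{The dust-Einstein system}\label{S:system}

\subsection{The initial value problem}
An \emph{initial data set} $(\Sigma,\bar g,\bar k,\bar\rho,\bar v)$ consists of a Riemannian $3$-manifold, a symmetric tensor $\bar k$, a function $\bar\rho\ge0$ and a vector field with $|\bar v|_{\bar g}<1$. All are smooth. With $E=\bar\rho/(1-|\bar v|_{\bar g}^2)$, they satisfy the constraints
\begin{equation}\label{E:constraints}
R(\bar g)-|\bar k|^2+(\tr\bar k)^2=2\Lambda+2E,\qquad
\dv\bar k-d\tr\bar k=-E\,\bar v^\flat .
\end{equation}
In a development with future unit normal $\nu$, we have $\bar k=g(\nabla^g_\cdot\nu,\cdot)$, and $u$ is parallel to $\nu+\bar v$. The field $u$ is defined also where $\rho=0$. Our singularities occur at positive density, so they do not depend on this convention.

\begin{definition}[\textbf{Shell crossing}]\label{D:shell}
An initial data set \emph{forms a shell crossing} if its maximal globally hyperbolic development contains a flow line of finite future proper length with the following properties.
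\begin{enumerate}
\item Along the line, $\rho$ is bounded above and below by positive multiples of the reciprocal of the remaining proper time.
\item To the future of $\Sigma$, the causal past of the line is covered by wave coordinates in which $g$ extends to the endpoint as a Lorentzian metric of class $C^{1/4}$. In these coordinates, the spatial differential of the flow map converges along the line to a matrix of rank two.
\end{enumerate}
\end{definition}

Since $R=4\Lambda+\rho$, such a line cannot be continued in any $C^2$ extension of the spacetime.

\subsection{Background solutions}
We perturb two kinds of flow. The first is free dust in Minkowski spacetime, with flow map $y\mapsto y+tV(y)$.

\begin{definition}[\textbf{Simple first caustic}]
Let $V\in C_c^\infty(B_1;\R^3)$, and let $T_V$ be the first positive time at which $\det(I+t\p_yV)$ has a zero. We say that $V$ has a \emph{simple first caustic} if $T_V<\infty$ and $\p_t\det(I+t\p_yV)<0$ at every zero with $t=T_V$.
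\end{definition}

This holds for an open and dense set of $V$, by Lemma \ref{L:generic}. The zeros need not be isolated. The second kind of flow is \eqref{E:LTB}.

\begin{definition}[\textbf{Nondegenerate first shell crossing}]
An LTB solution has a \emph{nondegenerate first shell crossing} at $(\st,\chi)=(0,0)$ if $r$, $w$ and $q$ are smooth and positive near this point, and at the point
\[
\sj=\p_\chi\sj=0,\qquad \p_\st\sj<0<\p_\chi^2\sj .
\]
\end{definition}

Thus the time at which the shell $\chi$ becomes singular has a nondegenerate minimum at $\chi=0$.

\subsection{The modified equations}
Put $v^\alpha=u^\alpha/u^0$, $v=(v^1,v^2,v^3)$ and
\[
n=\sqrt{-\det g}\,\rho\,u^0,\qquad D=\p_t+v^i\p_i,\qquad
P=-\frac{g^{\alpha\beta}}{g^{00}}\p_\alpha\p_\beta=-\p_t^2+2b^i\p_i\p_t+a^{ij}\p_i\p_j .
\]
We call a value of $(g,v)$ \emph{$L$-admissible} if
\[
|g|+|g^{-1}|+|v|\le L,\qquad g^{00}\le-\tfrac1L,\qquad
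g^{ij}\xi_i\xi_j\ge\tfrac1L|\xi|^2,\qquad g_{\alpha\beta}v^\alpha v^\beta\le-\tfrac1L ,
\]
and \emph{admissible} if this holds for some $L$. On admissible values, $u$ and $\rho/n$ are smooth functions of $(g,v)$. In wave coordinates, that is, when $g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=0$, the system \eqref{E:DE} becomes the \emph{modified system}
\begin{equation}\label{E:mod}
Pg=\mathcal Q+\Theta,\qquad Dv=f,\qquad Dn+n\dv v=0 .
\end{equation}
Here $\dv v=\p_iv^i$, $\mathcal Q=\sS(g)\,\p g\,\p g$, and
\[
\Theta_{\mu\nu}=\frac{2\Lambda g_{\mu\nu}+\rho(2u_\mu u_\nu+g_{\mu\nu})}{g^{00}},\qquad
f^i=-(\Gamma^i_{\alpha\beta}-v^i\Gamma^0_{\alpha\beta})v^\alpha v^\beta .
\]
We use only the following structure, in which the last formula follows from \eqref{E:mod}:
\begin{equation}\label{E:schem}
f=\sS(g,v)\,\p g,\qquad \Theta=\sS(g,v)\,(n,\Lambda),\qquad
D\Theta=\sS(g,v)\,(n,\Lambda)\,(\nabla v,\p g).
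\end{equation}

\subsection{Initial data for the modified system}
In a coordinate chart, an initial data set gives data for \eqref{E:mod} by
\begin{equation}\label{E:moddata}
\begin{gathered}
g_{00}=-1,\quad g_{0j}=0,\quad g_{ij}=\bar g_{ij},\quad v=\bar v,\quad \rho=\bar\rho,\\
\p_tg_{ij}=2\bar k_{ij},\quad \p_tg_{00}=-2\tr\bar k,\quad
\p_tg_{0j}=\bar g^{ab}(\p_a\bar g_{bj}-\tfrac12\p_j\bar g_{ab}).
\end{gathered}
\end{equation}
These data satisfy the wave coordinate condition at $t=0$.

\subsection{Local well-posedness and the continuation principle}
We quote the standard local theory. See \cite{FB,CBF} for the approach by Leray systems, \cite[Sect.~3.6]{HS} for the energy approach and the continuation principle (in a gauge that differs by lower-order terms), and \cite{CBG} for the gluing of developments.

\begin{theorem}[\textbf{Local theory}]\label{T:local}
\emph{(a)} Smooth admissible data for \eqref{E:mod} on $\T^3$, which need not satisfy the constraints, launch a unique smooth admissible solution on a maximal slab $[0,T_*)\times\T^3$. If $T_*<\infty$ and $(g,v)$ stays $L$-admissible for some $L$, then
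$\|g\|_{H^{22}}+\|\p_tg\|_{H^{21}}+\|v\|_{H^{21}}+\|n\|_{H^{20}}$ is unbounded on $[0,T_*)$.

\emph{(b)} Suppose that on an embedded ball $\{|x-x_0|<d\}$ the data arise by \eqref{E:moddata} from a piece of an initial data set. Let $c$ exceed the coordinate speed of all causal curves. Then on $\{0\le t<T_*,\ |x-x_0|<d-ct\}$ the coordinates are wave coordinates and \eqref{E:DE} holds. This region embeds in the maximal globally hyperbolic development of the initial data set.
\end{theorem}

\section{Data, norms and bootstrap assumptions}\label{S:boot}

\subsection{The class of data}
We measure the data in particle labels. This allows the initial slice to be very close to the singularity.

\begin{definition}[\textbf{Data of type $(L,\epsilon,T_0)$}]
Let $L\ge2$ and $0<\epsilon,T_0\le L$. Consider smooth data for \eqref{E:mod} and a smooth diffeomorphism $X_0$ of $\T^3$ with $X_0(y)-y$ periodic. Put
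\[
V=v(0,X_0),\quad m=n(0,X_0)\det\p_yX_0,\quad M_0(t,y)=\p_yX_0+t\p_yV,\quad J_0=\det M_0 ,
\]
and $T_1=(1+1/L)T_0$. The data are \emph{of type $(L,\epsilon,T_0)$} if the following hold.
\begin{enumerate}
\item[(D1)] $(g,v)$ is $L$-admissible at $t=0$, and $\|\p_yX_0\|_{C^{20}}+\|V\|_{C^{21}}\le L$.
\item[(D2)] $\|(\p g)(0,X_0)\|_{C^{21}}+\|m\|_{C^{20}}+|\Lambda|\le\epsilon$.
\item[(D3)] $T_0$ is the first positive zero of $\min_yJ_0$, and $\p_tJ_0\le-1/L$ at each point of $[0,T_1]\times\T^3$ where $J_0\le1/L$.
\end{enumerate}
\end{definition}

Our small parameter is
\[
\kappa=\epsilon\,T_0^{1/8}.
\]
It is small if gravity is weak, and also if gravity is strong but the caustic is near.

\begin{remark}[\textbf{(D3) is an open condition}]\label{R:open}
By (D3), $\min_yJ_0\ge\min\{1,T_0-t\}/L$ on $[0,T_0]$ and $\min_yJ_0\le-(t-T_0)/L$ on $[T_0,T_1]$. Hence a sufficiently small change of $V$, of size $\delta$ in $C^1$, changes $T_0$ by at most $C_L\delta$ and preserves (D3) with $2L$ in place of $L$.
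\end{remark}

Fix data of type $(L,\epsilon,T_0)$ and their solution on $[0,T_*)$. Let $X(t,y)$ be the flow of $v$ with $X(0,\cdot)=X_0$, and define
\[
M=\p_yX,\qquad J=\det M,\qquad \mu(t)=\min_yJ(t,y)>0,\qquad A^i_j=\p_jv^i .
\]
Using $X$, we also regard $J$ and $m$ as functions of $(t,x)$. A dot denotes the derivative along a flow line. We have
\begin{equation}\label{E:flow}
\dot M=AM,\quad \ddot M=(\nabla f)M,\quad \dot A+A^2=\nabla f,\quad \dot J=J\dv v,\quad n=m/J,\quad \dot m=0 .
\end{equation}

\begin{lemma}[\textbf{Bounds at the initial time}]\label{L:initial}
We have $\mu(0)\le C_LT_0$. At $t=0$,
\begin{align*}
|\nabla^{1+j}v|+\epsilon^{-1}|\nabla^{1+j}\p g|+\epsilon^{-1}|\nabla^jn|&\le C_L\,\mu(0)^{-1-3j/2}&&(0\le j\le20),\\
|\nabla^j\log J|+\epsilon^{-1}\mu(0)^{-1/2}|\nabla^jm|&\le C_L\,\mu(0)^{-3j/2}&&(j=1,2).
\end{align*}
\end{lemma}

\begin{proof}
The first claim follows from $|\p_tJ_0|\le C_L$. Say that $\phi(y)$ has order $(p,k)$ if $|\p_y^i\phi|\le C_LJ^{p-i/2}$ for $0\le i\le k$. The exponents $p$ add under multiplication. Since $J\le C_L$, a function bounded in $C^k$ has order $(0,k)$. Since $J>0$, Taylor's theorem gives Glaeser's inequality $|\p_yJ|^2\le2\|\p_y^2J\|_\infty J$. So $J$ has order $(1,20)$, and $1/J$ has order $(-1,20)$.

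Now $\nabla=J^{-1}(\adj\p_yX_0)^T\p_y$. Thus $\nabla$ takes order $(p,k)$ to order $(p-\frac32,k-1)$. It also takes a function bounded in $C^k$, $k\le21$, to one of order $(-1,k-1)$. Apply these facts to $V$, $\epsilon^{-1}\p g$, $\epsilon^{-1}m$, $\epsilon^{-1}m/J$ and $\nabla\log J=J^{-1}\nabla J$.
\end{proof}

\subsection{Bootstrap assumptions}
Fix $0\le T<\min\{T_*,T_1\}$, and on $[0,T]$ define the weight
\[
\tau(t)=\mu(T)+T-t .
\]
We assume that on $[0,T]\times\T^3$ the following hold, with $i=1,2$ and $j=0,1,2$:
\begin{align}
&(g,v)\text{ is $2L$-admissible},\tag{B1}\label{B1}\\
&J\ge\tau/K,\qquad |\nabla^i\log J|\le K\tau^{-3i/2},\qquad |\nabla^{1+j}v|\le K\tau^{-1-3j/2},\tag{B2}\label{B2}\\
&|\p g|\le K'\epsilon\,\tau^{-3/4},\qquad |\nabla^{1+j}\p g|\le K'\epsilon\,\tau^{-15/8-3j/2}.\tag{B3}\label{B3}
\end{align}
We will choose first $K\ge1$, then $K'\ge1$, and then the upper bound for $\kappa$. Through the end of Sect.~\ref{S:metric}, we assume \eqref{B1}--\eqref{B3}, that $(K')^3\kappa\le1$, and that
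\[
\eta=K'\kappa
\]
is sufficiently small in terms of $L$, $\ell$ and $K$.

By \eqref{B2} and Lemma \ref{L:initial}, $\tau\le\tau(0)\le K\mu(0)\les T_0\les1$. So the derivative bounds of Lemma \ref{L:initial} hold with $\tau(0)$ in place of $\mu(0)$ and $C$ in place of $C_L$. We measure the gravitational force by $\omega(t)=K'\epsilon\,\tau^{-7/8}$, which satisfies
\begin{equation}\label{E:omega}
\epsilon\tau+\omega\tau+\int_0^T\omega\,dt\les\eta .
\end{equation}

\subsection{Norms}
Besides the global $L^2$ norm, we use the localized norm
\[
\|\phi(t)\|_*=\sup_{x_0\in\R^3}\|\phi(t)\|_{L^2(\{|x-x_0|<\tau(t)\})}\les\tau^{3/2}\|\phi(t)\|_\infty .
\]
With suprema over $[0,T]$ and $(p_0,p_1,p_2)=(0,1,\frac52)$, we define one low-order norm and three top-order norms:
\begin{align*}
\cE&=\max_{0\le k\le2}\sup\tau^{p_k}\|\nabla^{1+k}\p g\|_*,&
\cV&=1+\sup\tau^{31}\|\nabla^{21}v\|,\\
\cN&=1+\epsilon^{-1}\sup\tau^{31}\|\nabla^{20}n\|,&
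\cG&=1+\epsilon^{-1}\sup\tau^{31}\|\nabla^{21}\p g\| .
\end{align*}
They are finite because the solution is smooth on $[0,T]$. The exponent $31$ is $1+\frac32\cdot20$.

\subsection{A counting principle}
For a positive function $\beta(t,x)$, we write
\[
\phi=O_j(\beta)\qquad\text{if}\qquad |\nabla^i\phi|\les\beta\,\tau^{-3i/2}\quad\text{for }0\le i\le j .
\]
Then $O_j(\beta)O_j(\beta')=O_j(\beta\beta')$ and $\nabla O_j(\beta)=O_{j-1}(\beta\tau^{-3/2})$. The bootstrap assumptions, \eqref{E:omega} and the chain rule give
\begin{equation}\label{E:count}
\begin{gathered}
\sS(g,v)=O_2(1),\qquad J^{\pm1}=O_2(J^{\pm1}),\qquad \nabla v=O_2(1/\tau),\\
\p g=O_2(\omega),\qquad \nabla\p g=O_2(\omega/\tau).
\end{gathered}
\end{equation}
By \eqref{E:schem}, $\nabla f=\sS(g,v)\nabla\p g+\sS(g,v)(\nabla g,\nabla v)\,\p g$. Therefore
\begin{equation}\label{E:f}
|f|\les\omega,\qquad \nabla f=O_2(\omega/\tau),\qquad |\p_tv|\les1/\tau .
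\end{equation}

\section{Preliminary linear inequalities}\label{S:linear}

\subsection{Estimates along the flow lines}

\begin{lemma}[\textbf{Jacobi fields}]\label{L:jacobi}
Let $\ddot Y=(\nabla f)Y$ along a flow line, and put $N=|Y|+\tau|\dot Y|$. For $0\le s\le t\le T$, we have $N(t)\les N(s)\les N(t)\tau(s)/\tau(t)$. In particular,
\begin{equation}\label{E:MM}
|M(s)M(t)^{-1}|\les\tau(s)/\tau(t),\qquad |M(t)M(s)^{-1}|\les1,\qquad J(t)\les J(s).
\end{equation}
\end{lemma}

\begin{proof}
We use $|\nabla f|\les\omega/\tau$ and $t-s\le\tau(s)$. Taylor's formula about $s$ and about $t$ gives
\[
N(t)\les N(s)+\int_s^t\omega N,\qquad
\frac{N(s)}{\tau(s)}\les\frac{N(t)}{\tau(t)}+\int_s^t\omega\,\frac N\tau .
\]
Now apply Gronwall's inequality and \eqref{E:omega}. For $Y=M\xi$ with $\xi$ constant, we have $\dot Y=AY$ and so $N\approx|Y|$. This gives the first two bounds in \eqref{E:MM}, and the third follows by taking determinants.
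\end{proof}

For a covariant spatial $k$-tensor $\Phi$ with values in $\R$ or $\R^3$, define
\[
(\cD\Phi)_{i_1\dots i_k}=D\Phi_{i_1\dots i_k}+\sum_{l=1}^k(\p_{i_l}v^j)\,\Phi_{i_1\dots j\dots i_k}.
\]

\begin{lemma}[\textbf{Transport estimate}]\label{L:transport}
Let $\cD\Phi+\sB\Phi=\Psi$, where $\sB$ is $0$, $\dv v$, or the matrix $A$ acting on the values of $\Phi$. Put $p=k$ in the first case and $p=k+3$ in the other two. Along each flow line,
\[
\tau(t)^p|\Phi(t)|\les\tau(0)^p|\Phi(0)|+\int_0^t\tau^p|\Psi|\,ds .
\]
The same inequality holds with $L^2(\T^3)$ norms in place of absolute values.
\end{lemma}

\begin{proof}
The pullback $\widetilde\Phi=\Phi(M\cdot,\dots,M\cdot)$ solves $\frac d{dt}\widetilde\Phi+\sB\widetilde\Phi=\widetilde\Psi$. In Duhamel's formula, each of the $k$ slots contributes a factor $|M(s)M(t)^{-1}|\les\tau(s)/\tau(t)$. It remains to bound the propagator of $\dot\phi=-\sB\phi$ from $s$ to $t$.

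For $\sB=\dv v$, it is $\det(M(s)M(t)^{-1})\les(\tau(s)/\tau(t))^3$. For $\sB=A$, let $Y$ be the Jacobi field with $Y(s)=0$ and $\dot Y(s)=\phi(s)$. By \eqref{E:flow}, $\dot Y-AY$ solves $\dot\phi=-A\phi$, so it equals $\phi$. Lemma \ref{L:jacobi} gives $\tau(t)|\phi(t)|\les N(t)\les\tau(s)|\phi(s)|$.

The $L^2$ version follows from Minkowski's inequality, since $dx=J\,dy$ and $J(t)\les J(s)$.
\end{proof}

\subsection{The key wave estimate}
The next proposition contains no spatial derivative of $F$. Its elliptic step is the one from \cite[Lemma 7.1]{HS}.

\begin{proposition}[\textbf{Wave estimate with a transported source}]\label{P:wave}
Let $\phi$, $F$ and $G$ be smooth, with $P\phi=F+G$ on $[0,T]\times\T^3$. Then
\begin{equation}\label{E:wave}
\|\nabla\p\phi(t)\|\les\|\nabla\p\phi(0)\|+\|F(0)\|+\int_0^t\Big(\|DF\|+\tau^{-1}\|F\|+\|\nabla G\|\Big)ds .
\end{equation}
The same inequality holds with $\|\cdot\|_*$ in place of $\|\cdot\|$ throughout.
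\end{proposition}

\begin{proof}
Steps 1--3 are valid on $\T^3$, and also on $\R^3$ for functions with compact spatial support.

\emph{Step 1: Energy inequalities.} For $U=(U_0,U_1,U_2,U_3)$, let
\[
\cL U=\big(\p_tU_0-2b^i\p_iU_0-a^{ij}\p_iU_j,\ \ \p_tU_j-\p_jU_0\big).
\]
Thus $\cL=\p_t+\sS^i(g)\p_i$ and $\cL\,\p\psi=(-P\psi,0)$. Differentiate $\int(U_0^2+a^{ij}U_iU_j)\,dx$ in time and integrate by parts. Since $\int_0^T\|\p g\|_\infty\les1$, this gives
\begin{equation}\label{E:energy}
\|U(t)\|\les\|U(s)\|+\int_s^t\|\cL U\|\qquad(s\le t).
\end{equation}
The commutators $[\cL,\nabla]$ and $[\cL,D]$ are first-order spatial operators. Their coefficients are bounded by $C|\p g|\les\omega$ and by $C(|\p g|+|\p v|)\les\tau^{-1}$ respectively. Applying \eqref{E:energy} to $\nabla\p\psi$ and to $D\p\psi$, we obtain
\begin{align}
\|\nabla\p\psi(t)\|&\les\|\nabla\p\psi(s)\|+\int_s^t\|\nabla P\psi\|,\label{E:en1}\\
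\|D\p\psi(t)\|&\les\|D\p\psi(0)\|+\int_0^t\Big(\|DP\psi\|+\tau^{-1}\|\nabla\p\psi\|\Big).\label{E:en2}
\end{align}
In \eqref{E:en1} we have removed the commutator by Gronwall's inequality.

\emph{Step 2: The elliptic inequality.} Substituting $\p_t=D-v^i\p_i$ gives
\[
P\psi=H^{ij}\p_i\p_j\psi-D\p_t\psi+(v^i+2b^i)D\p_i\psi,\qquad
H^{ij}=a^{ij}-b^iv^j-b^jv^i-v^iv^j .
\]
We have $H^{ij}\xi_i\xi_j=|g^{00}|^{-1}g^{-1}(\hat\xi,\hat\xi)$ for the covector $\hat\xi=(-v\cdot\xi,\xi)$. This covector annihilates the timelike vector $D$, so it is spacelike. By \eqref{B1} and compactness, $H$ is uniformly positive definite. Two integrations by parts give
\[
\Big|\int H^{ij}\p_i\p_j\psi\,\Delta\psi\,dx-\int H^{ij}\,\nabla\p_i\psi\cdot\nabla\p_j\psi\,dx\Big|
\les\|\nabla H\|_\infty\|\nabla\psi\|\,\|\nabla^2\psi\| .
\]
Since $|\nabla H|\les\tau^{-1}$ and $\p_i\p_t\psi=D\p_i\psi-v^j\p_j\p_i\psi$, we conclude that
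\begin{equation}\label{E:ell}
\|\nabla\p\psi\|\les\|D\p\psi\|+\|P\psi\|+\tau^{-1}\|\p\psi\| .
\end{equation}

\emph{Step 3: Dyadic decomposition.} Choose $\vartheta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\vartheta(2^j\tau)=1$ for $\tau>0$. Let
\[
F_j=\vartheta(2^j\tau)F,\qquad I_j=\{t\in[0,T]:\tfrac12\le2^j\tau(t)\le2\}.
\]
Let $\psi_j$ solve $P\psi_j=F_j$ with zero Cauchy data at $t=0$. It vanishes before $I_j$. Put
\[
Q_j(t)=\|F_j(0)\|+\int_{I_j\cap[0,t]}\Big(\|DF\|+\tau^{-1}\|F\|\Big).
\]
Let $t\in I_j$. We have $|DF_j|\les|DF|+\tau^{-1}|F|$ and $|\dv v|\les\tau^{-1}$. Differentiating $\|F_j\|^2$ therefore gives $\|F_j(t)\|\les Q_j(t)$. Since $\tau\approx2^{-j}$ on $I_j$, \eqref{E:energy} gives $\tau^{-1}\|\p\psi_j(t)\|\les Q_j(t)$. Also $D\p\psi_j(0)=(-F_j(0),0)$. Combining \eqref{E:en2} and \eqref{E:ell}, we find
\[
\|\nabla\p\psi_j(t)\|\les Q_j(t)+\int_{I_j\cap[0,t]}\tau^{-1}\|\nabla\p\psi_j\| .
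\]
Since $\int_{I_j}\tau^{-1}\le\log4$, Gronwall's inequality yields $\|\nabla\p\psi_j(t)\|\les Q_j(t)$ on $I_j$. After $I_j$ we have $P\psi_j=0$, and the bound persists by \eqref{E:en1}.

The intervals $I_j$ have bounded overlap. Hence the finite sum $\psi=\sum_j\psi_j$, which solves $P\psi=F$ with zero data, satisfies
\begin{equation}\label{E:psi}
\|\nabla\p\psi(t)\|\les\|F(0)\|+\int_0^t\Big(\|DF\|+\tau^{-1}\|F\|\Big).
\end{equation}
Applying \eqref{E:en1} to $\phi-\psi$ proves \eqref{E:wave}.

\emph{Step 4: Localization.} Lift to $\R^3$ and fix $x_0$. Choose $1\le c\les1$ so large that energy can only leave the cone $\mathcal C=\{(s,x):|x-x_0|\le c\tau(s)\}$ through its lateral boundary. Then \eqref{E:en1} holds with all norms taken over the cross-sections of $\mathcal C$.

Let $\zeta=\zeta_0((x-x_0)/c\tau)$, where $\zeta_0\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then $|D\zeta|\les\tau^{-1}$. Let $\psi$ solve $P\psi=\zeta F$ on $\R^3$ with zero data, and estimate it by \eqref{E:psi}. In $\mathcal C$ we have $P(\phi-\psi)=G$, so we can estimate $\phi-\psi$ there by the local form of \eqref{E:en1}. All norms on the right-hand sides are taken over balls of radius at most $2c\tau(s)$. Each such ball is covered by a bounded number of balls of radius $\tau(s)$. Taking the supremum over $x_0$ completes the proof.
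\end{proof}

\section{Estimates for the dust}\label{S:dust}

\subsection{Nearly conserved quantities}
Along the flow line with label $y$, define
\[
\lambda(t)=\sup_{0\le s\le t}J(s)/\tau(s).
\]
We write $(J\nabla)^k$ for any product of $k$ of the vector fields $J\p_i$.

\begin{lemma}[\textbf{Comparison with free dust}]\label{L:conserved}
Along each flow line, for $0\le t\le T$ and $k=1,2,3$,
\begin{align}
|J-J_0(t,y)|&\les\eta\,J_0(0,y),\label{E:c1}\\
|\dot J-\p_tJ_0(t,y)|&\les\eta\lambda,\label{E:c2}\\
|(J\nabla)^2J|&\le C_L+C\eta\lambda^3,\label{E:c3}\\
|(J\nabla)^kv|&\le C_L+C\eta\lambda^k\tau^{-(k-1)/2}.\label{E:c4}
\end{align}
\end{lemma}

\begin{proof}
Fix $t$, and use $s\in[0,t]$ as the time variable. Let
\[
Z(s,x)=x+(t-s)v(s,x).
\]
This is where a particle would be at time $t$ if gravity were switched off at time $s$. We have $DZ=(t-s)f$ and $t-s\le\tau(s)$. By \eqref{E:count} and \eqref{E:f},
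\begin{equation}\label{E:Z}
\nabla Z=O_2(1),\qquad \nabla DZ=O_2(\omega).
\end{equation}
For three functions, define $\{\phi_1,\phi_2,\phi_3\}=J\det(\nabla\phi_1,\nabla\phi_2,\nabla\phi_3)$. This is their Jacobian determinant with respect to the labels $y$. Since $D$ commutes with $\p_y$, it obeys the Leibniz rule on this bracket. Define
\begin{gather*}
\widetilde J=\{Z^1,Z^2,Z^3\},\\
W_1\phi=\{\phi,Z^2,Z^3\},\qquad W_2\phi=\{Z^1,\phi,Z^3\},\qquad W_3\phi=\{Z^1,Z^2,\phi\}.
\end{gather*}
By \eqref{E:Z} and the Leibniz rule, $W_i$ and $[D,W_i]$ are spatial vector fields with coefficients $O_2(J)$ and $O_2(\omega J)$ respectively.

Say that $\phi$ has \emph{size $(\beta,j)$} if $\phi=O_j(\beta)$ and $D\phi=O_j(\omega\beta)$. For $j=1,2$, the previous sentence shows that $W_i$ takes size $(\beta,j)$ to size $(\beta J\tau^{-3/2},j-1)$. By \eqref{E:Z}, $\widetilde J$ has size $(J,2)$. Since $DW_iv=W_if+[D,W_i]v$, the function $W_iv$ has size $(J/\tau,2)$. Consequently,
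\[
|D\widetilde J|\les\omega J,\qquad |DW^2\widetilde J|\les\omega\,(J/\tau)^3,\qquad
|DW^kv|\les\omega\,(J/\tau)^k\tau^{-(k-1)/2},
\]
where $W^k$ is any product of $k$ of the $W_i$.

We integrate these bounds along the flow line, using \eqref{E:omega}, $J(s)\les J(0)$ and $\tau(s)\ge\tau(t)$. At $s=t$ we have $Z=x$, and so
\[
\widetilde J=J,\qquad W_i=J\p_i,\qquad W_iv^i=\dot J .
\]
At $s=0$ we have $Z=X_0(y)+tV(y)$ and $v=V(y)$, and so $\widetilde J=J_0(t,y)$ and $W_iv^i=\p_tJ_0(t,y)$. There $W^2\widetilde J$ and $W^kv$ are polynomials in $t$ and in the $y$-derivatives of $X_0$ and $V$ of orders one to three. They are thus bounded by $C_L$. This proves all four inequalities.
\end{proof}

\subsection{Improvement of the assumptions on the dust}

\begin{proposition}[\textbf{Improved dust estimates}]\label{P:dust}
On $[0,T]$, the pair $(g,v)$ is $\frac32L$-admissible, and \eqref{B2} holds with a constant $C_L$ in place of $K$. Moreover,
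\begin{equation}\label{E:lambda}
\lambda\les J/\tau,\qquad \mu\approx\tau .
\end{equation}
\end{proposition}

\begin{proof}
Since $|Dg|+|Dv|\les\omega$, the pair $(g,v)$ changes by at most $C\eta$ along a flow line. This gives the first claim.

\emph{Step 1: Proof of \eqref{E:lambda}.} By \eqref{E:c2}, for $s\le t$,
\[
J(s)\le J(t)+(t-s)\big(C_L+C\eta\lambda(t)\big).
\]
Divide by $\tau(s)=\tau(t)+t-s$ and take the supremum over $s$. This gives $\lambda(t)\le J(t)/\tau(t)+C_L+C\eta\lambda(t)$. Since $\eta$ is small and $1\le KJ/\tau$, we obtain $\lambda\les J/\tau$. On a flow line with $J(T)=\mu(T)=\tau(T)$, we thus have $\lambda(T)\les1$. So $\mu\les\tau$ on $[0,T]$. The reverse inequality is part of \eqref{B2}.

\emph{Step 2: The lower bound for $J$.} The function $\mu$ is Lipschitz. At a time where it is differentiable, $\mu'=\dot J$ at any minimizing label $y$. At such a label $\lambda\les1$. By \eqref{E:c1} and \eqref{E:c2}, for small $\eta$,
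\[
|\mu-J_0(t,y)|\le\frac1{2L},\qquad |\mu'-\p_tJ_0(t,y)|\le\frac1{2L}.
\]
By (D3), $\mu'\le-1/(2L)$ at almost every time at which $\mu\le1/(2L)$. Hence, if $\mu(t)<1/(2L)$, then $\mu(t)\ge\mu(T)+(T-t)/(2L)\ge\tau(t)/(2L)$. Also $\tau\le\mu(T)+T_1\le C_L$ by \eqref{E:c1}. In all cases, therefore,
\begin{equation}\label{E:Jlow}
J\ge\tau/C_L,\qquad \tau\le C_L .
\end{equation}

\emph{Step 3: The derivatives of $h=\log J$.} We have $J\p_i(J\p_jJ)=J^3(\p_i\p_jh+2\p_ih\,\p_jh)$. By \eqref{E:c3}, \eqref{E:lambda} and \eqref{E:Jlow},
\[
|\nabla^2h+2\nabla h\otimes\nabla h|\le(C_L+C\eta)\tau^{-3}\le C_L\tau^{-3}.
\]
At a spatial maximum of $|\nabla h|^2$ we have $(\nabla^2h)\nabla h=0$. Contracting twice with $\nabla h$ there gives $2|\nabla h|^4\le C_L\tau^{-3}|\nabla h|^2$. So $|\nabla h|\le C_L\tau^{-3/2}$ everywhere, and then $|\nabla^2h|\le C_L\tau^{-3}$.

\emph{Step 4: The derivatives of $v$.} By \eqref{E:c4}, \eqref{E:lambda} and \eqref{E:Jlow},
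\[
J^{-k}|(J\nabla)^kv|\le C_L\tau^{-k}+C\eta\,\tau^{-k-(k-1)/2}\le C_L\tau^{-1-3(k-1)/2}.
\]
The difference $J^{-k}(J\nabla)^kv-\nabla^kv$ vanishes for $k=1$. For $k=2$ it is of the form $\nabla h\,\nabla v$. For $k=3$ it is a sum of terms $\nabla h\,\nabla^2v$, $\nabla^2h\,\nabla v$ and $(\nabla h)^2\nabla v$. Using Step 3, we obtain the required bounds for $k=1,2,3$ in turn.
\end{proof}

\subsection{The density}

\begin{lemma}[\textbf{Estimates for the matter source}]\label{L:source}
We have $n=O_2(\epsilon/\tau)$ and $\Theta=O_2(\epsilon/\tau)$. For $k=0,1,2$,
\begin{equation}\label{E:source}
|D\nabla^k\Theta|+\tau^{-1}|\nabla^k\Theta|\les\epsilon\,\tau^{-2-3k/2}.
\end{equation}
\end{lemma}

\begin{proof}
From $Dm=0$ we get $|m|\le\epsilon$, $\cD\nabla m=0$ and $\cD\nabla^2m=-(\nabla^2v^j)\p_jm$. Lemmas \ref{L:initial} and \ref{L:transport} give $|\nabla m|\les\epsilon\tau^{-1}$, and then
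\[
\tau^2|\nabla^2m|\les\epsilon\,\tau(0)^{-1/2}+\epsilon\int_0^t\tau^{-3/2}\les\epsilon\,\tau^{-1/2}.
\]
So $m=O_2(\epsilon)$ and $n=m/J=O_2(\epsilon/\tau)$. By \eqref{E:schem} and \eqref{E:count}, $\Theta=O_2(\epsilon/\tau)$ and $D\Theta=O_2(\epsilon/\tau^2)$. The commutator $[D,\nabla^k]\Theta$ is a sum of terms $\nabla^iv\,\nabla^{k+1-i}\Theta$ with $1\le i\le k$. Each is bounded by the right-hand side of \eqref{E:source}.
\end{proof}

\section{Estimates for the metric and for the top-order derivatives}\label{S:metric}

Differentiating \eqref{E:mod}, we get
\begin{equation}\label{E:commuted}
P\nabla^kg=\nabla^k\Theta+G_k,\qquad G_k=\nabla^k\mathcal Q+[P,\nabla^k]g .
\end{equation}
The coefficient of $\p_t^2$ in $P$ is constant. Therefore $\nabla G_k$ is a sum of terms
\begin{equation}\label{E:terms}
\sS(g)\prod_{i=1}^l\nabla^{a_i}\p g,\qquad l\ge2,\qquad a_1\ge\dots\ge a_l\ge0,\qquad \sum_{i=1}^l(a_i+1)=k+3 .
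\end{equation}

\subsection{Low-order estimates}

\begin{proposition}[\textbf{The curvature bound}]\label{P:low}
We have $\cE\les\epsilon$ and
\begin{equation}\label{E:curv}
|\p^2g|\les\epsilon\,\tau^{-7/4},\qquad |\p g|\les\epsilon\,\tau^{-3/4}.
\end{equation}
\end{proposition}

\begin{proof}
For $k=0,1,2$, apply the localized version of Proposition \ref{P:wave} to \eqref{E:commuted}, with $F=\nabla^k\Theta$. By Lemma \ref{L:initial} and \eqref{E:source}, the data and $F$ contribute at most
\[
C\epsilon\,\tau(0)^{1/2-3k/2}+C\epsilon\int_0^t\tau^{-1/2-3k/2}\,ds\les\epsilon\,\tau(t)^{-p_k}.
\]

Consider a term \eqref{E:terms} with $a_1\ge1$. Since $k\le2$, the other factors have $a_i\le1$, so they obey $|\nabla^{a_i}\p g|\les(\omega\tau)\tau^{-a_i-1}$. Their product is at most $C\omega\tau^{-(k+1-a_1)}$. Because $p_{j+1}\ge p_j+1$, the norm $\|\cdot\|_*$ of the term is at most $C\omega\cE\tau^{-p_k}$.

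If all the $a_i$ vanish, we use the first bound in \eqref{B3} on two of the $k+3$ factors. The norm of the term is then at most
\[
C\tau^{3/2}\|\p g\|_\infty^{k+3}\les(K'\epsilon)^2\omega\,\tau^{-k}\les(K'\epsilon)^2\omega\,\tau^{-p_k}.
\]
Integrating in time with \eqref{E:omega}, we arrive at $\cE\les\epsilon+\eta\cE+\eta(K'\epsilon)^2$. The last term equals $(K')^3\kappa\epsilon^2\le L\epsilon$. Hence $\cE\les\epsilon$.

Agmon's inequality \eqref{E:Agmon} on balls of radius $\tau$ now gives
\[
|\nabla\p g|^2\les\epsilon\tau^{-1}\cdot\epsilon\tau^{-5/2}.
\]
The same bound for $\p_t^2g$ follows from \eqref{E:mod}, because $|\Theta|\les\epsilon/\tau$ and $|\mathcal Q|\les K'\eta\,\epsilon\tau^{-7/4}$, with $K'\eta\le1$. Integrating $\p_t\p g$ in time gives the second bound in \eqref{E:curv}.
\end{proof}

\subsection{Top-order estimates}
In Lemma \ref{L:transport} each derivative costs one power of $\tau$, whereas our norms allow $\frac32$. At order twenty, the difference more than covers the fixed loss in that lemma.

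\begin{proposition}[\textbf{Top-order bounds}]\label{P:top}
We have $\cV+\cN+\cG\les1$.
\end{proposition}

\begin{proof}
We have $\|\nabla v\|\les\tau^{-1}$, $\|n\|\les\epsilon\tau^{-1}$ and, crudely, $\|\p g\|\les\epsilon\tau^{-10}$. The interpolation inequality \eqref{E:interp} and \eqref{E:omega} give
\begin{equation}\label{E:inter}
\begin{gathered}
\|\nabla^{20}v\|\les\cV^{19/20}\tau^{-59/2},\qquad \|\nabla^{19}n\|\les\epsilon\,\cN^{19/20}\tau^{-59/2},\\
\|\nabla^j\p g\|\les\epsilon\,\cG\,\tau^{-10-j}\les\eta\,\cG\,\tau^{-11-j}\qquad(0\le j\le21).
\end{gathered}
\end{equation}
We use these bounds and the product estimates \eqref{E:Moser} throughout.

\emph{Step 1: The velocity.} Let $\Phi=\nabla^{21}v$. Then $\cD\Phi+A\Phi$ is the sum of $\nabla^{21}f$ and of terms $\nabla^iv\,\nabla^{22-i}v$ with $2\le i\le20$. We view the latter as products of derivatives of $\nabla^2v$, and obtain
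\begin{align*}
\|\nabla^iv\,\nabla^{22-i}v\|&\les\|\nabla^2v\|_\infty\|\nabla^{20}v\|\les\cV^{19/20}\tau^{-32},\\
\|\nabla^{21}f\|&\les\|\nabla^{21}\p g\|+\omega\|\nabla^{21}(g,v)\|\les\eta(\cG+\cV)\tau^{-32}.
\end{align*}
Apply Lemma \ref{L:transport} with $p=24$. Since $p<31$, we have $\int_0^t\tau^{p-32}\les\tau(t)^{p-31}$. By Lemma \ref{L:initial}, the data contribute at most $C\tau(0)^{p-31}\le C\tau(t)^{p-31}$. Thus $\cV\les\cV^{19/20}+\eta(\cG+\cV)$, and so
\begin{equation}\label{E:V}
\cV\les1+\eta\,\cG .
\end{equation}

\emph{Step 2: The density.} Let $\Phi=\nabla^{20}n$. Then $\cD\Phi+(\dv v)\Phi$ is a sum of terms $\nabla^in\,\nabla^{21-i}v$ with $0\le i\le19$. For $i=0$, the $L^2$ norm is at most $C\epsilon\cV\tau^{-32}$. For $i\ge1$, it is at most
\[
C\|\nabla n\|_\infty\|\nabla^{20}v\|+C\|\nabla^2v\|_\infty\|\nabla^{19}n\|\les\epsilon\,(\cV+\cN^{19/20})\tau^{-32}.
\]
Lemma \ref{L:transport} with $p=23$ gives $\cN\les\cV+\cN^{19/20}$. Hence $\cN\les\cV$.

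\emph{Step 3: The metric.} Put $\mathcal U=\cV+\eta\cG$. By \eqref{E:inter} and Step 2,
\[
\|\nabla^{20}(g,v)\|\les\mathcal U\tau^{-30},\qquad
\|\nabla^{20}(\nabla v,\p g)\|+\epsilon^{-1}\|\nabla^{20}n\|\les\mathcal U\tau^{-31}.
\]
Also $|(n,\Lambda)|\les\epsilon/\tau$ and $|(\nabla v,\p g)|\les1/\tau$. So \eqref{E:schem} gives
\[
\|\nabla^{20}\Theta\|\les\epsilon\,\mathcal U\tau^{-31},\qquad \|\nabla^{20}D\Theta\|\les\epsilon\,\mathcal U\tau^{-32}.
\]
Furthermore,
\[
\|[D,\nabla^{20}]\Theta\|\les\|\nabla v\|_\infty\|\nabla^{20}\Theta\|+\|\nabla\Theta\|_\infty\|\nabla^{20}v\|\les\epsilon\,\mathcal U\tau^{-32}.
\]
For $k=20$, a term \eqref{E:terms} has $L^2$ norm at most
\[
C\omega^{l-1}\|\nabla^{23-l}\p g\|\les(\omega\tau)^{l-1}\epsilon\,\cG\,\tau^{-32}\les\eta\,\epsilon\,\cG\,\tau^{-32}.
\]
Proposition \ref{P:wave} and Lemma \ref{L:initial} now give $\cG\les\cV+\eta\cG$. Together with \eqref{E:V} and Step 2, this proves the proposition for small $\eta$.
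\end{proof}

\begin{corollary}[\textbf{Improved metric estimates}]\label{C:metric}
The bounds \eqref{B3} hold with $K'$ replaced by a constant that depends only on $L$, $\ell$ and $K$.
\end{corollary}

\begin{proof}
The bounds for $\p g$ and $\nabla\p g$ follow from \eqref{E:curv}. Apply \eqref{E:Sob} to $\nabla^3\p g$ on balls of radius $d=\tau^{19/12}\les\tau$. By Propositions \ref{P:low} and \ref{P:top},
\[
|\nabla^3\p g|\les d^{-3/2}\big(\epsilon\tau^{-5/2}+d^{18}\epsilon\tau^{-31}\big)=2\epsilon\,\tau^{-15/8-3}.
\]
The bound for $\nabla^2\p g$ follows from the second inequality in \eqref{E:interp}.
\end{proof}

\section{The formation of shell crossings}\label{S:main}

\subsection{Blowup for the modified system}

\begin{theorem}[\textbf{Blowup for the modified system}]\label{T:mod}
Given $L$ and $\ell$, there are $\kappa_0>0$ and $C$ with the following property. Suppose that the data are of type $(L,\epsilon,T_0)$ and that $\kappa=\epsilon T_0^{1/8}\le\kappa_0$. Then the maximal time of existence satisfies $|T_*-T_0|\le C\kappa T_0$. On $[0,T_*)\times\T^3$, the pair $(g,v)$ is $2L$-admissible, and
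\begin{equation}\label{E:final}
|\p g|\le\frac{C\epsilon}{(T_*-t)^{3/4}},\qquad |\p^2g|\le\frac{C\epsilon}{(T_*-t)^{7/4}},\qquad
|\nabla v|+\frac{|\rho|}\epsilon\le\frac C{T_*-t}.
\end{equation}
The metric extends to a Lorentzian metric of class $C^{1/4}$ on $[0,T_*]\times\T^3$. There is a label $y_*$ such that
\begin{equation}\label{E:label}
C^{-1}\le\frac{J(t,y_*)}{T_*-t}\le C\quad(0\le t<T_*),\qquad |J_0(T_*,y_*)|\le C\kappa T_0 ,
\end{equation}
and $M(t,y_*)$ converges to a matrix of rank two as $t\to T_*$.
\end{theorem}

\begin{proof}
\emph{Step 1: The bootstrap argument.} Let $K$ be twice the largest of the constants $C_L$ in Lemma \ref{L:initial} and Proposition \ref{P:dust}. Let $K'$ be at least twice the constant in Corollary \ref{C:metric}, and so large that \eqref{B3} holds for $T=0$. This is possible by Lemma \ref{L:initial}. Then choose $\kappa_0$ small. From now on $\eta\approx\kappa$.

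Consider the set of $T\in[0,\min\{T_*,T_1\})$ for which \eqref{B1}--\eqref{B3} hold on $[0,T]$, with the weight $\tau$ belonging to $T$. It contains $0$. It is relatively closed, because $\tau$ is positive and depends continuously on $T$. It is open by Proposition \ref{P:dust} and Corollary \ref{C:metric}. So it is the whole interval.

\emph{Step 2: The solution breaks down.} Choose $y_0$ with $J_0(T_0,y_0)=0$. Then $J_0(0,y_0)\les T_0$. By (D3) and \eqref{E:c1}, for $T_0\le t<\min\{T_*,T_1\}$,
\[
0<J(t,y_0)\le-(t-T_0)/L+C\kappa T_0 .
\]
So $\min\{T_*,T_1\}\le(1+C\kappa)T_0<T_1$, which means that $T_*\le(1+C\kappa)T_0$.

Suppose that $\mu(T)$ is bounded below along a sequence $T\to T_*$. Then so are the corresponding weights. By Proposition \ref{P:top} and the pointwise estimates, the norm in Theorem \ref{T:local}(a) is bounded on $[0,T_*)$, which is a contradiction. Thus $\mu(T)\to0$ as $T\to T_*$.

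Letting $T\to T_*$, we see that all of our estimates hold on $[0,T_*)$ with $\tau=T_*-t$. This gives \eqref{E:final} and $\mu\approx T_*-t$. To compare $g$ at two points at a small distance $d$, join them by a path that first moves a time $d$ into the past. The bound for $\p g$ shows that $g$ changes by at most $C\epsilon d^{1/4}$. The limit metric is Lorentzian by admissibility.

\emph{Step 3: The singular flow line.} Let $t_i\to T_*$, let $y_i$ minimize $J(t_i,\cdot)$, and let $y_*$ be a limit point of the $y_i$. By \eqref{E:lambda}, $J(t,y_i)\les T_*-t$ for $t\le t_i$. Passing to the limit and using $J\ge\mu$ gives the first part of \eqref{E:label}. In particular $J_0(0,y_*)\les T_0$, so \eqref{E:c1} gives the second part. If $T_*<T_0$, then (D3) yields
\[
0\le J_0(T_0,y_*)\le C\kappa T_0-(T_0-T_*)/L .
\]
This completes the estimate for $T_*$.

Finally, $M(t)-M_0(t)=\int_0^t(t-s)(\nabla f)M\,ds$. By \eqref{E:f} and \eqref{E:MM}, the integrand is at most $C\omega$. So $M(t,y_*)$ has a limit $M_*$, with $\det M_*=0$ and $|M_*-M_0(T_*,y_*)|\les\kappa$. By (D3), at $(T_*,y_*)$ we have $\tr((\adj M_0)\p_yV)=\p_tJ_0\le-1/L$. Hence $\adj M_*\ne0$ for small $\kappa$, and $M_*$ has rank two.
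\end{proof}

\begin{corollary}[\textbf{Return to the dust-Einstein system}]\label{C:return}
In Theorem \ref{T:mod}, let $c$ exceed the coordinate speed of all causal curves. Suppose that $m(y_*)>0$. Suppose also that on a ball about $X_0(y_*)$ of radius greater than $2cT_*$, the data arise from an initial data set by \eqref{E:moddata}. Then this initial data set forms a shell crossing.
\end{corollary}

\begin{proof}
The flow line with label $y_*$ and its causal past lie in the region of Theorem \ref{T:local}(b). By admissibility, proper time along the line is comparable to $t$, and $\rho\approx n=m(y_*)/J$. Theorem \ref{T:mod} gives both parts of Definition \ref{D:shell}.
\end{proof}

\subsection{Statement and proof of the main theorems}

\begin{theorem}[\textbf{Shell crossing in dilute clouds}]\label{T:weak}
Let $V\in C_c^\infty(B_1;\R^3)$ satisfy $|V|<1$ and have a simple first caustic. There are $\varepsilon_0>0$ and $C$, depending only on $V$, with the following property. Suppose that an initial data set contains a coordinate ball $\overline B_{2+3T_V}$ on which
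\[
\|\bar g-\delta\|_{C^{22}}+\|\bar k\|_{C^{21}}+\|\bar\rho\|_{C^{20}}+\|\bar v-V\|_{C^{21}}+|\Lambda|\le\varepsilon\le\varepsilon_0 ,
\]
where $\delta$ is the Euclidean metric, and that $\bar\rho>0$ on $\overline B_1$. Then it forms a shell crossing. This happens at a wave coordinate time $T_*$ with $|T_*-T_V|\le C\varepsilon$. In the past of the singular flow line, \eqref{E:final} holds with $\epsilon=\varepsilon$, and $g$ stays within $C\varepsilon$ of the Minkowski metric.
\end{theorem}

\begin{proof}
Take $\ell=6+6T_V$ and $X_0(y)=y$. Choose a cutoff supported in $B_{2+3T_V}$ and equal to $1$ on $B_{1+3T_V}$. Use it to interpolate between the data \eqref{E:moddata} and the Minkowski data with $v=0$ and $n=0$.

By compactness, $\det(I+t\p_yV)$ satisfies (D3) for some $L$. By Remark \ref{R:open}, after increasing $L$, our data are of type $(L,C\varepsilon,T_0)$ with $|T_0-T_V|\le C\varepsilon$. So Theorem \ref{T:mod} applies for small $\varepsilon$.

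Outside $B_1$ we have $J_0=1+O(\varepsilon)$. Hence $y_*\in B_1$ by \eqref{E:label}, and $m(y_*)>0$. Integrating \eqref{E:final} in time shows that $g$ is within $C\varepsilon$ of the Minkowski metric. We can thus apply Corollary \ref{C:return} with $c=\frac54$ and the ball of radius $3T_V$ about $y_*$.
\end{proof}

\begin{corollary}[\textbf{Asymptotically flat data}]\label{C:AF}
Let $\Lambda=0$, and let $V$ be as in Theorem \ref{T:weak}. There are asymptotically flat initial data sets on $\R^3$ with $\bar v=V$ and compactly supported density, such that every initial data set sufficiently close to one of them in $C^{22}(\overline B_{2+3T_V})$ forms a shell crossing. By varying $V$, such data can be taken arbitrarily close to the Minkowski data, with any finite number of derivatives and with the weights of Lemma \ref{L:AF}.
\end{corollary}

\begin{proof}
Use Lemma \ref{L:AF} with $e>0$ on $\overline B_1$ and $\alpha$ small. The hypotheses of Theorem \ref{T:weak} then hold with strict inequalities, so they hold for all nearby data. For the last claim, replace $V$ by a small positive multiple of itself, which again has a simple first caustic.
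\end{proof}

\begin{theorem}[\textbf{Stability of LTB shell crossings}]\label{T:LTB}
Let $\Lambda\in\R$, and consider an LTB solution with a nondegenerate first shell crossing at $(0,0)$. Every neighborhood of this sphere contains a compact, spherically symmetric, spacelike annulus $\mathcal A\subset\{\st<0\}$ with the following property. If an initial data set contains a region that is sufficiently close in $C^{22}$ to the data induced on $\mathcal A$, then it forms a shell crossing.
\end{theorem}

\begin{proof}
We construct slices at a small time $\sigma>0$ before the singularity, on which the connection coefficients are smooth in the labels, uniformly in $\sigma$. In this proof, constants depend on the LTB solution but not on $\sigma$.

\emph{Step 1: The slices.} For $|\chi|\le\chi_0$, with $\chi_0$ small, solve
\[
\frac{d\st}{d\chi}=\sj\tanh\psi,\qquad \frac{d\psi}{d\chi}=-\p_\st\sj,\qquad \frac{dz}{d\chi}=\frac{\sj}{\cosh\psi},\qquad
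(\st,\psi,z)|_{\chi=0}=(-\sigma,0,0).
\]
This is a smooth system, so all derivatives of the solution are bounded uniformly in $\sigma$. We have $|\psi|\les|\chi|$ and $|\sj|\les|\st|+\chi^2$. Gronwall's inequality, and then Taylor expansion of $\sj$ at $(0,0)$, give
\begin{equation}\label{E:slice}
|\st+\sigma|\les\chi^2(\sigma+\chi^2),\qquad \sj\approx\sigma+\chi^2,\qquad |z|\approx\sigma|\chi|+|\chi|^3 .
\end{equation}
Let $e_0=\p_\st$ and $e_1=\sj^{-1}\p_\chi$. The curve defines a spacelike hypersurface with unit radial tangent and unit normal
\[
\p_z=\sinh\psi\,e_0+\cosh\psi\,e_1,\qquad \nu=\cosh\psi\,e_0+\sinh\psi\,e_1 .
\]
The frame $(e_0,e_1)$ is parallel along $e_0$, while $\nabla^g_{e_1}e_0=(\p_\st\sj/\sj)e_1$ and $\nabla^g_{e_1}e_1=(\p_\st\sj/\sj)e_0$. The equation for $\psi$ therefore says that $\nabla^g_{\p_z}\p_z=0$. So the radial component of $\bar k$ vanishes, and the induced data are
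\[
\bar g=dz^2+r^2g_{\mathbb S^2},\qquad \bar k=r\,\nu(r)\,g_{\mathbb S^2},\qquad \bar v=-\tanh\psi\,\p_z,\qquad \bar\rho=\frac q{r^2\sj}.
\]

\emph{Step 2: Uniform bounds.} For $\theta\in\mathbb S^2$, use the coordinates $x=(1+z)\theta$ and the labels $y=(1+\chi)\theta$. This defines $X_0$. Since $e_1(r)=w$, the functions
\[
\p_zr=\sinh\psi\,\p_\st r+w\cosh\psi,\qquad \nu(r)=\cosh\psi\,\p_\st r+w\sinh\psi
\]
are smooth in $\chi$, uniformly in $\sigma$. The Cartesian components of $\bar g$, $\nabla\bar g$, $\bar k$ and $\bar v$ are smooth functions of $x$, $r$, $\p_zr$, $\nu(r)$ and $\psi$. By \eqref{E:moddata}, $(\p g)(0,X_0)$ and $V$ are thus uniformly smooth in $y$. A direct computation gives
\begin{equation}\label{E:LTBJ}
m=\frac q{(1+\chi)^2},\qquad
J_0=\Big(\frac{1+z-t\tanh\psi}{1+\chi}\Big)^2\Big(\frac{\sj}{\cosh\psi}+\frac{t\,\p_\st\sj}{\cosh^2\psi}\Big).
\end{equation}

We extend these data to the torus with $\ell=4$. Extend $z(\chi)$, with uniform bounds, so that $z=\chi$ for $|\chi|\ge\frac12$ and $dz/d\chi\gtrsim1$ for $|\chi|\ge\chi_0$. This extends $X_0$. Fix $z_1>0$, independent of $\sigma$, with $2z_1<|z(\pm\chi_0)|$. Choose a fixed cutoff in $x$, equal to $1$ for $|z|\le z_1$ and supported in $|z|<2z_1$. Use it to interpolate $(g,\p_tg,v,n)$ with the Minkowski data.

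For $0\le t\les\sigma$, we have $J_0\gtrsim1$ where $|z|\ge z_1$. Where $|z|\le z_1$, \eqref{E:slice} and \eqref{E:LTBJ} give $J_0(0,y)\approx\sigma+\chi^2$ and $-\p_tJ_0\approx1$. So the extended data are of type $(L,L,T_0)$, with $L$ independent of $\sigma$ and $T_0\approx\sigma$.

\emph{Step 3: Perturbation.} Let $\mathcal A=\{|z|\le\sigma^{9/10}\}$. By \eqref{E:slice}, $|\chi|\les\sigma^{3/10}$ on $\mathcal A$, and so $\st=-\sigma+O(\sigma^{6/5})<0$ there.

Given nearby data on $\mathcal A$, form \eqref{E:moddata}. Interpolate the result with the data of Step 2, by a cutoff supported in $\mathcal A$ and equal to $1$ on $\mathcal A'=\{|z|\le\frac12\sigma^{9/10}\}$. Keep the same map $X_0$. If the perturbation is small enough in terms of $\sigma$, then $m>0$ on $\mathcal A$. By Remark \ref{R:open}, the new data are of type $(2L,2L,T_0')$ with $T_0'\approx\sigma$. Since $\kappa\les\sigma^{1/8}$, Theorem \ref{T:mod} applies for small $\sigma$, with constants independent of $\sigma$.

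By \eqref{E:label}, $J(0,y_*)\les\sigma$. So $|\chi|\les\sigma^{1/2}$ and $|z|\les\sigma^{3/2}$ at $y_*$. By admissibility we may take $c\les1$. The ball of radius $3cT_*\les\sigma$ about $X_0(y_*)$ then lies in $\mathcal A'$ for small $\sigma$. Fix such a $\sigma$ and apply Corollary \ref{C:return}.
\end{proof}

\appendix

\section{Construction of Initial Data}\label{A:data}

Both lemmas use classical methods: Thom transversality, as in \cite{ASZ,CEH}, and the conformal method of Lichnerowicz and York.

\begin{lemma}[\textbf{Simple first caustics are generic}]\label{L:generic}
The set of $V\in C_c^\infty(B_1;\R^3)$ with a simple first caustic is open in $C^1$ and dense in $C^\infty$.
\end{lemma}

\begin{proof}
Openness follows from Remark \ref{R:open}. Let $V\ne0$. For $t<T_V$, the map $y+tV(y)$ is a proper local diffeomorphism of $\R^3$, and hence a diffeomorphism. It fixes the complement of $B_1$, so it preserves $B_1$. Thus $T_V\le2/\|V\|_\infty$.

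Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on an open set $\mathcal O$ containing the support of $V$. For a constant matrix $S$, let $V_S=V+\zeta Sy$. For small $S$ the time $T_{V_S}$ is bounded, so the first zeros of $J_0=\det(I+t\p_yV_S)$ lie in $\mathcal O$. By parametric transversality, for almost every $S$ the map
\[
(0,\infty)\times\mathcal O\ni(t,y)\mapsto t^{-1}I+\p_yV+S
\]
is transverse to the sets of matrices of rank $2$, $1$ and $0$. These have codimensions $1$, $4$ and $9$. So rank $0$ does not occur.

Near a point of rank $1$, $J_0$ is a nonvanishing multiple of the determinant of a $2\times2$ Schur complement, whose four entries are local coordinates. Thus $J_0$ has a critical point there with indefinite Hessian, and it takes negative values at earlier times. Such a point is not a first zero.

At a first zero the rank is therefore $2$, and $dJ_0\ne0$. Since $J_0\ge0$ up to that time, $\p_yJ_0=0$ and $\p_tJ_0\le0$. Hence $\p_tJ_0<0$.
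\end{proof}

\begin{lemma}[\textbf{Solutions of the constraints}]\label{L:AF}
Let $\Lambda=0$. Let $V$ and $e\ge0$ be smooth and compactly supported on $\R^3$, with $|V|<1$. For small $\alpha>0$ there is an initial data set with $\bar v=V$, $\bar g=\varphi^4\delta$ and $E=\alpha e\varphi^{-10}$, such that for all $j\ge0$,
\[
(1+|x|)^{1+j}|\nabla^j(\varphi-1)|+(1+|x|)^{2+j}|\nabla^j\bar k|\le C_j\alpha .
\]
\end{lemma}

\begin{proof}
Put $\bar k=\varphi^{-2}\hat k$, where $\hat k_{ij}=\p_iY_j+\p_jY_i-\frac23\delta_{ij}\dv Y$. The constraints \eqref{E:constraints} become
\[
\Delta Y+\tfrac13\nabla\dv Y=-\alpha eV,\qquad -8\Delta\varphi=|\hat k|^2\varphi^{-7}+2\alpha e\varphi^{-5}.
\]
The first system is elliptic with constant coefficients. Convolution with its fundamental solution gives $|\nabla^j\hat k|\le C_j\alpha(1+|x|)^{-2-j}$. Write the second equation as
\[
\varphi=1+\frac1{32\pi|x|}*\big(|\hat k|^2\varphi^{-7}+2\alpha e\varphi^{-5}\big).
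\]
For $1\le\varphi\le2$, the expression in parentheses and its derivative in $\varphi$ are $O(\alpha(1+|x|)^{-4})$. So for small $\alpha$, the right-hand side is a contraction on the continuous functions with $1\le\varphi\le2$. The fixed point satisfies $\varphi-1=O(\alpha(1+|x|)^{-1})$. Rescaled interior elliptic estimates give the bounds for its derivatives.
\end{proof}

\section{Sobolev-Moser Inequalities}\label{A:Sobolev}

The following inequalities are standard; for \eqref{E:Moser}, see \cite[Appendix B]{HS}. On $\T^3$, if $a_1+\dots+a_l=k$, then
\begin{equation}\label{E:Moser}
\Big\|\prod_{i=1}^l\nabla^{a_i}\phi_i\Big\|\le C\sum_{i=1}^l\|\nabla^k\phi_i\|\prod_{j\ne i}\|\phi_j\|_\infty,\qquad
\|\nabla^k\sS(\phi)\|\le C\|\nabla^k\phi\| .
\end{equation}
In the second inequality, $k\ge1$ and $\phi$ takes values in a fixed compact subset of the domain of $\sS$. For $0\le j\le k$,
\begin{equation}\label{E:interp}
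\|\nabla^j\phi\|\le C\|\phi\|^{1-j/k}\|\nabla^k\phi\|^{j/k},\qquad
\|\nabla\phi\|_\infty^2\le C\|\phi\|_\infty\|\nabla^2\phi\|_\infty .
\end{equation}
On a ball $B\subset\R^3$ of radius $d$, with universal constants,
\begin{align}
\|\phi\|_{L^\infty(B)}^2&\le C\big(\|\nabla\phi\|_{L^2(B)}+d^{-1}\|\phi\|_{L^2(B)}\big)\big(\|\nabla^2\phi\|_{L^2(B)}+d^{-2}\|\phi\|_{L^2(B)}\big),\label{E:Agmon}\\
\|\phi\|_{L^\infty(B)}&\le Cd^{-3/2}\big(\|\phi\|_{L^2(B)}+d^{18}\|\nabla^{18}\phi\|_{L^2(B)}\big).\label{E:Sob}
\end{align}

\end{document}
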